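\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\KL}{KL}
\newcommand{\En}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Energy and randomized communication}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Boolean matrix $F$, let $\R(F)$ be its randomized communication complexity and let $\gamma_2(F)$ be its factorization norm, a weighted form of graph energy. An argument from the 1990s gives $\R(F)=O(\gamma_2(F)^2)$, while Chattopadhyay, Mande and Sherif found matrices with $\R(F)=\Omega(\gamma_2(F))$. We show that the correct exponent is $1$: if $\gamma_2(F)\le\gamma$ and $\gamma\ge2$, then
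\[\R(F)=O(\gamma\log^9\gamma).\]
\end{abstract}

\noindent
\textbf{Keywords:} Graph energy, Factorization norm, Communication complexity

\noindent
\textbf{MSC2020:} 68Q11, 05C50, 15A60.

\section{Introduction}

Let $F$ be a $\{0,1\}$-matrix with finite row set $X$ and finite column set $Y$. We view $F$ as a bipartite graph and call its rows and columns \emph{vertices}. Alice holds $x\in X$ and Bob holds $y\in Y$. The \emph{randomized communication complexity} $\R(F)$ is the least number of bits they must exchange, using public coins, to compute $F(x,y)$ with error probability at most $1/3$ on every input.

The \emph{factorization norm} $\gamma_2(F)$ is the least $\gamma$ for which there are real vectors $u_x,v_y$ with
\begin{equation}\label{eq:fact}
F(x,y)=\langle u_x,v_y\rangle,\qquad |u_x|^2\le\gamma,\qquad |v_y|^2\le\gamma .
\end{equation}
Equivalently, it is the largest trace norm of $[\sqrt{\mu(x)}F(x,y)\sqrt{\nu(y)}]$ over probability measures $\mu$ on $X$ and $\nu$ on $Y$. This trace norm is half the energy of the corresponding weighted bipartite graph. See \cite{BHT,LS} for background.

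In 1997, Grolmusz \cite{Gro} proved that a Boolean function $F$ on $\{0,1\}^n\times\{0,1\}^n$ satisfies $\R(F)=O(\|\widehat F\|_1^2)$, where $\|\widehat F\|_1$ is the sum of the absolute values of its Fourier coefficients. He conjectured that a polylogarithmic bound holds. We always have $\gamma_2(F)\le\|\widehat F\|_1$, and the quadratic bound extends to
\begin{equation}\label{eq:quadratic}
\R(F)=O(\gamma_2(F)^2);
\end{equation}
see Linial and Shraibman \cite{LS}. Chattopadhyay, Mande and Sherif \cite{CMS} refuted Grolmusz's conjecture with the function $\mathrm{SINK}\circ\mathrm{XOR}$, which for every $m$ has
\begin{equation}\label{eq:sink}
\gamma_2(F)\le\|\widehat F\|_1\le m\qquad\text{and}\qquad \R(F)=\Omega(m).
\end{equation}
This leaves the following problem.

\begin{problem}\label{prob}
Determine the least $c\in[1,2]$ such that $\R(F)\le\gamma^{c+o(1)}$ for all Boolean matrices $F$ with $\gamma_2(F)\le\gamma$.
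\end{problem}

To our knowledge, no exponent below $2$ was known. The quadratic bound is the one quoted in the recent papers of Balla, Hambardzumyan and Tomon \cite{BHT} and of Goh and Hatami \cite{GH}. It cannot be improved for promise problems. Indeed, the matrix $[\langle x,y\rangle/\sqrt n]$ on $\{\pm1\}^n$ has factorization norm at most $\sqrt n$, and Chakrabarti and Regev \cite{CR} proved that distinguishing its entries $\ge1$ from its entries $\le-1$ takes $\Omega(n)$ bits.

We solve Problem \ref{prob} by showing that $c=1$.

\begin{theorem}\label{thm:main}
If $F$ is a Boolean matrix with $\gamma_2(F)\le\gamma$ and $\gamma\ge2$, then
\[\R(F)=O(\gamma\log^9\gamma).\]
\end{theorem}

\begin{corollary}
If $F$ is a Boolean function on $\{0,1\}^n\times\{0,1\}^n$ with $\|\widehat F\|_1\le M$ and $M\ge2$, then $\R(F)=O(M\log^9M)$.
\end{corollary}

By \eqref{eq:sink}, both bounds are optimal up to the logarithmic factor. We do not know whether that factor can be removed. The bound \eqref{eq:quadratic} also holds for the approximate factorization norm \cite{LS}, which our proof does not cover. A Boolean matrix of rank $r$ has $\gamma_2(F)\le\sqrt r$, so Theorem \ref{thm:main} may be compared with the deterministic bound $O(\sqrt r)$ of Sudakov and Tomon \cite{ST}. Our bound depends on neither the rank nor the size of $F$.

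The main idea comes from the proof by Kumar and Pragada \cite{KP} of Fajtlowicz's conjecture on energy and independence number. They delete a neighbourhood, take a Schur complement of the optimal solution to the semidefinite program for energy, and average the loss in trace. In Section \ref{sec:deletion} we do this for many neighbourhoods at once. For a sparse matrix, $O(\log\gamma)$ bits then lower a reduced form of the energy by a constant. Deletion combined with projection also appears in \cite{BHT}, and our use of hashing is in the spirit of H\aa stad and Wigderson \cite{HW}.

Section \ref{sec:regular} brings us to the sparse case. It uses measure decompositions of small entropy, as in Eldan \cite{Eld}; the extraction of a linear term from a bounded power series, as in M\'ela \cite{Mel} and Pisier \cite{Pis}; and entrywise cubes, as in R\"aty, Sudakov and Tomon \cite{RST}. Section \ref{sec:main} combines the two steps.

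\section{Neighbourhood deletion inequality}\label{sec:deletion}

Fix $F$ and vectors as in \eqref{eq:fact}. We may assume that $\gamma$ exceeds a large absolute constant. Set
\[
\ell=\log\gamma,\quad D=\gamma^2,\quad K=D^{53},\quad \tau=D^{-54},\quad \delta=\tau^3,\quad \sigma=\delta^2\gamma^{-5},\quad \eps=\ell^{-8}.
\]
Logarithms are natural unless a base is shown.

Let $\zeta$ be a measure on $X\times Y$ with mass $\|\zeta\|$ and marginals $\mu,\nu$. We ignore vertices of measure zero. The \emph{energy} $\En_\zeta(G)$ of a real matrix $G$ is the sum of its singular values $s_k$ as an operator $L^2(\nu)\to L^2(\mu)$. Write $G(x,y)=\sum_k s_kf_k(x)g_k(y)$ for the singular value decomposition. The vectors $p_x=(\sqrt{s_k}f_k(x))_k$ and $q_y=(\sqrt{s_k}g_k(y))_k$ form the \emph{balanced factorization} of $G$. They satisfy
\[\int p_xp_x^\top d\mu=\int q_yq_y^\top d\nu=\mathrm{diag}(s_k).\]
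The following standard fact is the bipartite, weighted form of the semidefinite program for energy in \cite{ACJR}.

\begin{lemma}\label{lem:sdp}
If $G(x,y)=\langle p_x,q_y\rangle$, then
\[\En_\zeta(G)\le\Big(\int|p_x|^2d\mu\int|q_y|^2d\nu\Big)^{1/2}\le\frac12\int\big(|p_x|^2+|q_y|^2\big)d\zeta ,\]
with equality for the balanced factorization.
\end{lemma}

In particular, $\En_{\zeta_1+\zeta_2}(G)\ge\En_{\zeta_1}(G)+\En_{\zeta_2}(G)$. For a probability measure $\zeta$, define the \emph{reduced energy}
\[\En^*(\zeta)=\inf_{H}\big\{\En_\zeta(F-H)+\tau\rank H\big\}.\]
It is concave in $\zeta$, and $0\le\En^*(\zeta)\le\gamma$ by \eqref{eq:fact}.

For probability measures $\mu,\nu$, let $V(\mu,\nu)$ be the squared distance in $L^2(\mu\otimes\nu)$ from $F$ to the functions of the form $a(x)+b(y)$. Let $Z$ be the difference between $F$ and the nearest such function. The integer-valued \emph{mixed difference}
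\[F_{x'y'}(x,y)=F(x,y)-F(x,y')-F(x',y)+F(x',y')\]
is unchanged when $F$ is replaced by $Z$. Thus, for independent $x,x'\sim\mu$ and $y,y'\sim\nu$,
\begin{equation}\label{eq:mixed}
\E\,F_{x'y'}(x,y)^2=4V(\mu,\nu)\qquad\text{and}\qquad \E_{x',y'}F_{x'y'}=Z.
\end{equation}

Given a balanced factorization $(p,q)$, put $S=\int p_xp_x^\top d\mu$. A \emph{cell} is a nonempty set $W$ of rows together with an orthogonal projection $\Pi$ such that
\begin{equation}\label{eq:cell}
\rank\Pi\le K,\qquad \tr(\Pi S)\le K\mu(W),\qquad |\Pi p_x|^2\ge\tfrac14\quad\text{for all }x\in W.
\end{equation}
Cells of columns are defined in the same way. We find cells inside neighbourhoods.

\begin{lemma}\label{lem:cells}
Let $\|\zeta\|\le1$, and let $G$ have entries in $\{0,\pm1,\pm2\}$. Suppose that all vectors in the balanced factorization of $G$ have squared length at most $D$, and that the nonzero rows of $G$ have measure at least $1/D$. Then there are disjoint cells, all on the same side, of total measure at least $D^{-6}/2$.
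\end{lemma}

\begin{proof}
For $d\in2^{\mathbb Z}$, let $P_d$ be the spectral projection of $S$ onto $[d/D^2,D^2d]$. Put
\[G_d(x,y)=\langle P_dp_x,q_y\rangle,\qquad E_d=\{(x,y):|G_d(x,y)|\ge1/2\},\qquad m_d=\tr(P_dS).\]
We regard $E_d$ as a bipartite graph and measure its edges by $\mu\otimes\nu$.

Let $x$ be a nonzero row. Choose $d$ with $d\le p_x^\top Sp_x<2d$, and note that $p_x^\top Sp_x=\int G(x,y)^2d\nu$. The nonzero entries of this row have measure at least $d/4$. The component of $p_x$ with eigenvalues above $D^2d$ has squared length at most $2/D^2$, so it contributes at most $1/4$ in absolute value to every entry. The component with eigenvalues below $d/D^2$ contributes a function of squared $L^2(\nu)$-norm at most $d/D$. This function exceeds $1/4$ in absolute value on a set of measure at most $16d/D\le d/8$. Since $G$ is integral, $x$ has degree at least $d/8$ in $E_d$. Hence
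\begin{equation}\label{eq:edges}
\sum_d\frac{(\mu\otimes\nu)(E_d)}{d}\ge\frac1{8D}.
\end{equation}

A vertex with vector $w$ has degree at most $4w^\top P_dSw\le4D^2d\,|P_dw|^2\le4D^3d$ in $E_d$. Moreover,
\[\sum_d|P_dw|^2\le(4\log_2D+1)D\le D^2/4.\]
So each vertex satisfies $\sum_d\deg_{E_d}/d\le D^4$, and also $\sum_dm_d\le D^2$.

Take a maximal family of disjoint cells, using both sides. It suffices to show that its total measure is at least $D^{-6}$, so suppose otherwise. Deleting these cells lowers the sum in \eqref{eq:edges} by at most $D^{-2}$ and leaves at least $D^{-2}$. Hence, for some $d$, the remaining graph $E\subseteq E_d$ has edge measure $e>0$ with
\[e\ge D^{-4}d\,m_d.\]
Let $H=G_d1_E$. H\"older's inequality for Schatten norms gives
\[\frac e4\le\int HG_d\,d(\mu\otimes\nu)\le\|H\|_4\|G_d\|_{4/3},\qquad\text{where}\quad \|G_d\|_{4/3}^4\le D^2d\,m_d^3.\]
Thus $\|H\|_4^4\ge ed^2/(256D^{14})$. The left side is a weighted count of closed $4$-walks in $E$, and the entries of $H$ are at most $D$ in absolute value. So there is an edge $(x_0,y_0)\in E$ whose neighbourhoods $A=N_E(y_0)$ and $B=N_E(x_0)$ span edges of $E$ of measure at least $d^2/D^{19}$.

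Let $\Pi\le P_d$ be the spectral projection of $\int_AP_dp_xp_x^\top P_d\,d\mu$ onto the eigenvalues at least $d/D^{24}$. Since $\mu(A),\nu(B)\le4D^3d$, we have
\[\rank\Pi\le4D^{28},\qquad \tr(\Pi S)\le4D^{30}d,\qquad \int_{A\times B}\langle(P_d-\Pi)p_x,q_y\rangle^2\le\frac{4d^2}{D^{20}}.\]
By Markov's inequality, edges of measure at least $d^2/(2D^{19})$ in $A\times B$ satisfy $|\langle\Pi p_x,\Pi q_y\rangle|\ge1/4$. Each of them has an end whose vector satisfies $|\Pi w|^2\ge1/4$. By the degree bound, the set $W$ of such ends on one of the two sides has measure at least $d/(16D^{22})$. Then $(W,\Pi)$ is a new cell, contrary to maximality.
\end{proof}

We allow our protocols an extra operation, which will be simulated in Section \ref{sec:main}. In a \emph{list query}, one player holds a label $c$ and the other holds a list $L$. Both are told whether $c\in L$, and if so both learn $c$. The query is charged $\log((|L|+1)D)$ bits.

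A protocol keeps a record of some information known to both players. Its \emph{state} is the conditional distribution of the input given this record. Information left out of the record is not used again. Successive states form a martingale, so a concave function of the state does not increase in expectation.

\begin{lemma}[Neighbourhood deletion inequality]\label{lem:deletion}
Let $\zeta$ be a probability measure whose marginals satisfy $V(\mu,\nu)\le\tau^2/4$. There is a protocol, with at most one list query and expected cost $O(\ell)$ under $\zeta$, that either answers, gives up, or continues in a new state $\zeta'$. It gives a wrong answer with probability at most $1/D$, and
\begin{equation}\label{eq:deletion}
\E\Big[\Big(\En^*(\zeta')+\frac1{10}\Big)1_{\mathrm{continue}}\Big]+\frac D2\Pr[\mathrm{give\ up}]\le\En^*(\zeta)+2\tau .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:mixed}, some mixed difference $G=F_{x'y'}$ has $L^2(\mu\otimes\nu)$-norm at most $\tau$. The matrix $F-G$ has rank at most $2$, and two bits suffice to compute its entry at the input.

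Let $H$ be any matrix, of rank $k$ say. Then $G$ differs from $F-H$ by a matrix of rank at most $k+2$. So the singular values of $G$ after the first $k+2$ have sum at most $\En_\zeta(F-H)$. The first $k+2$ have sum at most $\tau\sqrt{k+2}$. Therefore
\begin{equation}\label{eq:start}
\En_\zeta(G)\le\En^*(\zeta)+2\tau.
\end{equation}

We now delete vertices in stages, without communication. Start with $\zeta_0=\zeta$. At stage $i$, take the balanced factorization $(p,q)$ of $G$ for $\zeta_i$ and do the following.
\begin{enumerate}[(a)]
\item If some vector has squared length greater than $D$, delete its vertex.
\item Otherwise, if the nonzero rows have measure at least $1/D$, delete the cells given by Lemma \ref{lem:cells}.
\item Otherwise, stop.
\end{enumerate}
Let $\zeta_{i+1}$ be the restriction of $\zeta_i$ to the surviving pairs, without normalization, and put $\eta_i=\zeta_i-\zeta_{i+1}$. Lemma \ref{lem:sdp} gives
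\begin{equation}\label{eq:stage}
e_i:=\frac12\int\big(|p_x|^2+|q_y|^2\big)d\eta_i\le\En_{\zeta_i}(G)-\En_{\zeta_{i+1}}(G).
\end{equation}

There are at most $2D^6$ stages of type (b). Each player announces whether their vertex is deleted, the type of the stage that deletes it, and the number of earlier stages of type (b). This takes $O(\ell)$ bits. If neither vertex is deleted, the players answer $(F-G)(x,y)$. By (c), the probability of a wrong answer is at most $1/D$. If the first deletion of $x$ or $y$ has type (a), they give up. For such a stage, $e_i\ge\frac D2\|\eta_i\|$.

Otherwise, both players know the stage $i$ of type (b) at which the first deletion occurs, and they record it. By symmetry, suppose that its cells $(W_c,\Pi_c)$ consist of rows. Alice holds the label $c(x)$ of her cell. Bob holds the list
\[L(y)=\{c:|\Pi_cq_y|^2>1/(DK)\}.\]
They make a list query. If $c(x)\in L(y)$, they record $c(x)$. If not, they publicly choose a uniformly random function $h$ from the labels to $\{1,\dots,\lceil DK^2\rceil\}$, Alice sends $h(c(x))$, and they record $h$ and this value. In both cases they continue.

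Writing $\nu_i$ for the column marginal of $\zeta_i$, we obtain from \eqref{eq:cell} that
\begin{equation}\label{eq:list}
\int\sum_c|\Pi_cq_y|^2d\nu_i=\sum_c\tr(\Pi_cS)\le K\|\eta_i\|.
\end{equation}
Summing over the stages, the expected size of the list is at most $DK^2$. By Jensen's inequality, the expected cost of the protocol is $O(\ell)$.

\begin{claim}\label{cl:stage}
Stage $i$ contributes at most $e_i$ to the expectation in \eqref{eq:deletion}.
\end{claim}

\begin{proof}
On the deleted rows, write $G=G'+G''$, where
\[G'(x,y)=\langle\Pi_{c(x)}p_x,q_y\rangle,\qquad G''(x,y)=\langle p_x-\Pi_{c(x)}p_x,q_y\rangle.\]
For fixed $h$, the outcomes split $\eta_i$ into measures $\eta^{\omega}$. Passing from $p_x$ to $p_x-\Pi_{c(x)}p_x$ is the Schur complement step, and it lowers the squared length by at least $1/4$. Lemma \ref{lem:sdp} therefore gives
\[\sum_\omega\En_{\eta^\omega}(G'')\le e_i-\tfrac18\|\eta_i\|.\]

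If the outcome reveals the cell, then $G'$ has rank at most $K$ on the relevant rows. It can then be absorbed into $H$ in the definition of $\En^*$, together with $F-G$.

If the outcome is the value $b=h(c(x))$, then on the relevant rows
\[G'(x,y)=\Big\langle \mathbf e_{c(x)}\otimes\Pi_{c(x)}p_x,\ \sum_{c:\,h(c)=b}\mathbf e_c\otimes\Pi_cq_y\Big\rangle ,\]
where the $\mathbf e_c$ are orthonormal. For such an input, $c(x)\notin L(y)$. Also, any other label has the same value as $c(x)$ with probability at most $1/(DK^2)$. Lemma \ref{lem:sdp}, the Cauchy--Schwarz inequality and \eqref{eq:list} yield
\[\E_h\sum_b\En_{\eta^b}(G')\le\big(D\|\eta_i\|\big)^{1/2}\Big(\frac{\|\eta_i\|}{DK}+\frac{K\|\eta_i\|}{DK^2}\Big)^{1/2}=\sqrt{2/K}\,\|\eta_i\|.\]
By the triangle inequality for energy, the contribution of the stage is at most
\[e_i+\Big(-\frac18+\tau(K+2)+\sqrt{2/K}+\frac1{10}\Big)\|\eta_i\|\le e_i.\qedhere\]
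\end{proof}

Thus the left side of \eqref{eq:deletion} is at most $\sum_ie_i$. The inequality follows from \eqref{eq:stage} and \eqref{eq:start}.
\end{proof}

\section{Regular measures}\label{sec:regular}

In this section we use only the fixed vectors \eqref{eq:fact}. For a probability measure $\mu$ on $X$, let $\bar u_\mu$ and $S_\mu$ be the mean and covariance matrix of $u_x$. Define $\bar v_\nu$ and $T_\nu$ similarly. Then
\[Z(x,y)=\langle u_x-\bar u_\mu,v_y-\bar v_\nu\rangle\qquad\text{and}\qquad V(\mu,\nu)=\tr(S_\mu T_\nu).\]

Write $\tilde u=u_x-\bar u_\mu$. Let $\tilde u_k$ be its coordinates in an eigenbasis of $S_\mu$, with eigenvalues $\lambda_k$. We call $\mu$ \emph{regular} if, for all probability measures $\mu'$ and all functions $h$ with $\E_\mu h=0$,
\begin{align}
|\bar u_{\mu'}-\bar u_\mu|^2&\le\eps\KL(\mu'\|\mu),\label{eq:R1}\\
\sum_{k,l}\frac{(\E_\mu[h\tilde u_k\tilde u_l])^2}{\max(\lambda_k,\lambda_l)+\sigma}&\le\eps\,\E_\mu h^2.\label{eq:R2}
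\end{align}
Here $\KL$ denotes relative entropy. Set
\[\varphi(s)=\int_0^s\Big(1+\log\frac{\gamma+\sigma}{t+\sigma}\Big)dt,\qquad \Phi(\mu)=\tr\varphi(S_\mu).\]
The function $\varphi$ is concave and increasing on $[0,2\gamma]$, and $\varphi'\ge1$ on $[0,\gamma]$. The covariance of a mixture dominates the average of the covariances. Hence $\Phi$ is concave, and $0\le\Phi=O(\gamma\ell)$. We use the same definitions on $Y$.

\begin{lemma}\label{lem:decomp}
Every probability measure $\mu$ is a finite convex combination $\sum_a\alpha_a\mu_a$ of regular measures such that
\[\eps\sum_a\alpha_a\KL(\mu_a\|\mu)\le\Phi(\mu)-\sum_a\alpha_a\Phi(\mu_a).\]
\end{lemma}

\begin{proof}
Let $\Psi(\mu')=\eps\KL(\mu'\|\mu)+\Phi(\mu')$ on the simplex of measures supported on the support of $\mu$. By Carath\'eodory's theorem, some finite decomposition of $\mu$ with positive weights minimizes $\sum_a\alpha_a\Psi(\mu_a)$. Comparison with the trivial decomposition gives the stated inequality.

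The convex envelope of $\Psi$ has a supporting affine function at the interior point $\mu$. Each $\mu_a$ minimizes the difference between $\Psi$ and this function. Fix $a$, put $S=S_{\mu_a}$, and centre $u$ at $\bar u_{\mu_a}$. For $\mu'$ supported on the support of $\mu_a$, we have
\[S_{\mu'}=S+\Delta-ww^\top,\qquad\text{where}\quad \Delta=\E_{\mu'}\tilde u\tilde u^\top-S,\quad w=\bar u_{\mu'}-\bar u_{\mu_a}.\]
The function $\KL(\mu'\|\mu)-\KL(\mu'\|\mu_a)$ is affine in $\mu'$, and first-order terms vanish at the minimizer $\mu_a$. Minimality therefore reads
\begin{equation}\label{eq:min}
\eps\KL(\mu'\|\mu_a)+\tr\varphi(S+\Delta-ww^\top)-\tr\varphi(S)-\tr(\varphi'(S)\Delta)\ge0.
\end{equation}
By concavity, the last three terms sum to at most $-w^\top\varphi'(S)w\le-|w|^2$. This proves \eqref{eq:R1}.

Next take $\mu'=(1+th)\mu_a$ with $t\to0$. By monotonicity, \eqref{eq:min} remains true without the term $ww^\top$. The second derivative of $\tr\varphi$ at $S$ in a symmetric direction $C$ is
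\[\sum_{k,l}\frac{\varphi'(\lambda_k)-\varphi'(\lambda_l)}{\lambda_k-\lambda_l}\,C_{kl}^2\le-\sum_{k,l}\frac{C_{kl}^2}{\max(\lambda_k,\lambda_l)+\sigma},\]
where the quotient means $\varphi''(\lambda_k)$ if $\lambda_k=\lambda_l$ (see \cite[Chapter V]{Bha}). Since $\KL(\mu'\|\mu_a)=\frac12t^2\E h^2+O(t^3)$, we obtain \eqref{eq:R2}.
\end{proof}

\begin{lemma}\label{lem:regular}
If $\mu$ and $\nu$ are regular, then $V(\mu,\nu)=O(\delta)$.
\end{lemma}

\begin{proof}
Let $\theta$ be a unit vector and $s>0$. Applying \eqref{eq:R1} to $\mu$ conditioned on the event $\langle\tilde u,\theta\rangle\ge s$ shows that this event has probability at most $e^{-s^2/\eps}$. Integrating the tail, every probability measure $\mu'\le\mu/\delta$ satisfies
\begin{equation}\label{eq:op}
\|\E_{\mu'}\tilde u\tilde u^\top\|_{\mathrm{op}}\le\eps':=\eps\big(1+\log(2/\delta)\big)=O(\ell^{-7}).
\end{equation}
The same holds for $\nu$.

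Given covariance matrices $S$ and $T$, let $P_i$ and $Q_i$ be their spectral projections onto $[2^{i-1}\sigma,2^i\sigma)$ for $1\le i\le n$. Here $n=O(\ell)$ is chosen so that these intervals cover $[\sigma,\gamma]$. The eigenvalues below $\sigma$ contribute at most $2\sigma\gamma$ to $\tr(ST)$.

\begin{claim}\label{cl:coarse}
If $\mu'\le\mu/\delta$ and $\nu'\le\nu/\delta$ are probability measures, then $V(\mu',\nu')\le10^{-6}$.
\end{claim}

\begin{proof}
Put $S=S_{\mu'}$, $T=T_{\nu'}$ and $V=\tr(ST)$, and suppose that $V>10^{-6}$. Some block $P_iS^{1/2}T^{1/2}Q_j$ has squared Frobenius norm at least $V/(2n^2)$. Its rank is at most $\gamma/\sigma$. So its singular values $s_1\ge s_2\ge\cdots$ satisfy, for some $r$,
\[rs_r^2\ge V/\Lambda,\qquad\text{where}\quad\Lambda=2n^2\big(1+\log(\gamma/\sigma)\big)=O(\ell^3).\]
Let $\lambda=2^{i-1}\sigma$ and $\lambda'=2^{j-1}\sigma$. Then $s_r^2\le4\lambda\lambda'$, so $r\lambda\lambda'\ge V/(4\Lambda)$. Also $\lambda,\lambda'\le1$ by \eqref{eq:op}.

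Let the columns of $U$ and $U'$ be the first $r$ left and right singular vectors of the block. Put $t=\ell^{9/2}$ and
\[A=\sqrt{t\lambda}\,U^\top S^{-1/2},\qquad B=\sqrt{t\lambda'}\,U'^\top T^{-1/2},\]
taking inverses on the ranges of $P_i$ and $Q_j$. Then $\|A\|_{\mathrm{op}}^2\le t$ and $ASA^\top=t\lambda I_r$, and similarly for $B$. Moreover,
\begin{equation}\label{eq:theta}
\tr(ASTB^\top)=t\sqrt{\lambda\lambda'}\sum_{k\le r}s_k\ge\Theta:=t\sqrt{\lambda\lambda'rV/\Lambda}\ge\frac{tV}{2\Lambda}=\Omega(\ell^{3/2}).
\end{equation}

Let $x\sim\mu'$ and $z=Au_x+g$, where $g$ is an independent standard Gaussian vector in $\mathbb R^r$. Let $\mu'_z$ be the conditional law of $x$ given $z$. Put $\bar S=\E S_{\mu'_z}$ and $\Delta=S-\bar S$, so that $\Delta$ is the covariance of $\bar u_{\mu'_z}$. The mutual information of $x$ and $z$ is at most $\frac12\tr(ASA^\top)=t\lambda r/2$. Since $t\lambda r=\Omega(\ell^{3/2})$ exceeds $\log(1/\delta)$, inequality \eqref{eq:R1} gives
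\[\tr\Delta\le\E|\bar u_{\mu'_z}-\bar u_\mu|^2\le\eps\big(t\lambda r/2+\log(1/\delta)\big)\le2\eps t\lambda r.\]
Define $\bar T$ and $\Delta'=T-\bar T$ in the same way. Using $0\preceq\Delta\preceq S$, we get
\[|\tr(A\Delta TB^\top)|\le\|A\Delta^{1/2}\|_F\,\|\Delta^{1/2}T^{1/2}\|_F\,\|T^{1/2}B^\top\|_{\mathrm{op}}\le\sqrt{2\eps t^2\lambda r\cdot V\cdot t\lambda'}=\sqrt{2\eps t\Lambda}\;\Theta.\]
The same bound holds for $|\tr(A\bar S\Delta'B^\top)|$. As $\eps t\Lambda=O(\ell^{-1/2})$, it follows from \eqref{eq:theta} that
\begin{equation}\label{eq:linear}
\tr(A\bar S\bar TB^\top)\ge\Theta/2=\Omega(\ell^{3/2}).
\end{equation}

Let $m(g)$ be the average of $\bar u_{\mu'_{Au_x+g}}$ over $x\sim\mu'$. It lies in the convex hull of the vectors $u_x$. The derivative of $\bar u_{\mu'_z}$ with respect to $z$ is $S_{\mu'_z}A^\top$, so Gaussian integration by parts gives $\E[m(g)g^\top]=\bar SA^\top$. Define $m'(g)$ similarly on the column side.

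For independent standard Gaussian vectors $g,g'$ and $\rho\in[-1,1]$, Hermite expansion gives
\[\E\big\langle m(g),\,m'\big(\rho g+\sqrt{1-\rho^2}\,g'\big)\big\rangle=\sum_{k\ge0}c_k\rho^k,\]
where $\sum_k|c_k|\le\gamma$ and $c_1=\tr(A\bar S\bar TB^\top)$. The left side lies in $[0,1]$, because every entry of $F$ does. The truncation of the series at degree $\lceil\log_2\gamma\rceil$ is thus bounded by $2$ on $[-1/2,1/2]$. Bernstein's inequality for polynomials gives $|c_1|=O(\ell)$, which contradicts \eqref{eq:linear}.
\end{proof}

From now on, $S=S_\mu$, $T=T_\nu$ and $V=\tr(ST)$, and expectations are over $\mu\otimes\nu$. Write $F=c+Z$. Then $c(x,y)=a(x)+b(y)-\E F$, where $a$ and $b$ are the row and column means of $F$.

\begin{claim}\label{cl:lower}
We have $\E[(1-2c)Z^3]\ge V/2-O(\delta)$.
\end{claim}

\begin{proof}
Partition $X$ into $300$ classes on which $a$ varies by at most $1/300$. Partition $Y$ likewise using $b$. Let $\mu',\nu'$ be the conditional measures on a row class and a column class, both of measure at least $\delta$. By \eqref{eq:R1}, their means differ from $\bar u_\mu,\bar v_\nu$ by vectors of squared length at most $\eps'$. Claim \ref{cl:coarse} and \eqref{eq:op} give
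\[\E_{\mu'\otimes\nu'}Z^2\le10^{-6}+2\eps'^2<300^{-2}.\]
So $c$ is within $1/300$ of $\{0,1\}$ at some point of this pair of classes, and within $0.01$ at all of its points. Such pairs of classes cover all but $O(\delta)$ of the measure.

At each covered point, either $|Z|\le0.01$ or $(1-2c)Z\ge0.9$. In both cases,
\[(1-2c)Z^3\ge0.9Z^2-0.01|Z|.\]
Mixed differences are integers, so \eqref{eq:mixed} implies $\E|Z|\le4V$. Since $|c|,|Z|\le2$ everywhere, the claim follows.
\end{proof}

\begin{claim}\label{cl:upper}
If $\phi$ is a function of $x$ alone or of $y$ alone and $|\phi|\le2$, then $|\E[\phi Z^3]|\le30\eps'n^4V+O(\delta)$.
\end{claim}

\begin{proof}
By symmetry, let $\phi=\phi(x)$. Put $Z_{ij}=\langle P_i\tilde u,Q_j\tilde v\rangle$ and $Z^*=\sum_{i,j}Z_{ij}$, and write $\|\cdot\|$ for the $L^2$-norm. The functions $Z_{ij}$ are orthogonal, and $\sum\|Z_{ij}\|^2\le V$. We have $\|Z-Z^*\|^2\le2\sigma\gamma$ and $|Z^*|\le4\gamma$. So replacing $Z$ by $Z^*$ changes $\E[\phi Z^3]$ by $O(\gamma^2\sqrt{\sigma\gamma})=O(\delta)$.

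Let $i\ge i'$, let $h(x)$ have mean zero, and let $(f_k)$ be orthonormal linear functions of $P_i\tilde u$. By \eqref{eq:R2} and Bessel's inequality,
\begin{equation}\label{eq:block}
\sum_k\big|\E[hf_kP_{i'}\tilde u]\big|^2\le3\eps\|h\|^2.
\end{equation}
The same holds on the column side.

Consider three blocks $Z_k=Z_{i_kj_k}$, $k=1,2,3$. They can be numbered so that $i_1\ge i_2$ and $j_3\ge j_2$. To see this, take a block with the least $i$. If another block has $j$ at least as large, these two serve as $Z_2$ and $Z_3$. Otherwise, take the block with the least $i$ as $Z_3$ and a block with the greatest $i$ among the other two as $Z_1$.

Write $Z_2=\langle w,w'\rangle$ with $w=P_{i_2}\tilde u$ and $w'=Q_{j_2}\tilde v$. Write $\phi Z_3=Z_3'+\beta(y)$ with $\beta=\E_x[\phi Z_3]$. Both terms have norm at most $2\|Z_3\|$. Take singular value decompositions
\[Z_1=\sum_ks_kf_k(x)g_k(y),\qquad Z_3'=\sum_ls'_lf'_l(x)g'_l(y).\]
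All the singular functions have mean zero. The $f_k$ are linear in $P_{i_1}\tilde u$, and the $g'_l$ are linear in $Q_{j_3}\tilde v$. By the Cauchy--Schwarz inequality and \eqref{eq:block},
\begin{align*}
|\E[Z_1Z_2Z_3']|&=\Big|\sum_{k,l}s_ks'_l\big\langle\E[f'_lf_kw],\,\E[g_kg'_lw']\big\rangle\Big|\\
&\le\Big(\sum_ls_l'^2\sum_k|\E[f'_lf_kw]|^2\Big)^{1/2}\Big(\sum_ks_k^2\sum_l|\E[g_kg'_lw']|^2\Big)^{1/2}\le6\eps\|Z_1\|\|Z_3\|.
\end{align*}
The function $\beta$ has mean zero, and $|\E[f_kw]|^2\le\eps'$ by \eqref{eq:op}. If $j_1\ge j_2$, then \eqref{eq:block} gives
\[|\E[\beta Z_1Z_2]|=\Big|\sum_ks_k\big\langle\E[f_kw],\,\E[\beta g_kw']\big\rangle\Big|\le\sqrt{3\eps\eps'}\,\|Z_1\|\|\beta\|\le4\eps'\|Z_1\|\|Z_3\|.\]
If $j_1<j_2$, the same estimate holds with $Z_1$ and $Z_2$ interchanged. Hence
\[|\E[\phi Z_1Z_2Z_3]|\le10\eps'\sum_{k<l}\|Z_k\|\|Z_l\|.\]
Summing over all ordered triples gives at most $30\eps'n^2\big(\sum_{i,j}\|Z_{ij}\|\big)^2\le30\eps'n^4V$.
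\end{proof}

Finally, $1-2c=(1-2a(x))+2(\E F-b(y))$. Claims \ref{cl:lower} and \ref{cl:upper} give $V/2\le60\eps'n^4V+O(\delta)$. Since $\eps'n^4=O(\ell^{-3})$, we conclude that $V=O(\delta)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We use the following result of Harsha, Jain, McAllester and Radhakrishnan \cite{HJMR}. Let $x$ and $a$ be finite random variables with mutual information $I$. Using public coins, a player who holds $x$ can send one message of expected length $O(I+1)$, after which both players know a sample of $a$ with the correct conditional distribution given $x$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Yao's minimax principle, it suffices to fix a distribution on the inputs and find a protocol with error at most $1/3$ under it. This distribution is the initial state, and the protocol proceeds in rounds.

Let the current state be $\zeta$, with marginals $\mu$ and $\nu$. Take the decompositions $\mu=\sum_a\alpha_a\mu_a$ and $\nu=\sum_b\beta_b\nu_b$ of Lemma \ref{lem:decomp}, and put
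\[I=\sum_a\alpha_a\KL(\mu_a\|\mu),\qquad I'=\sum_b\beta_b\KL(\nu_b\|\nu).\]

\medskip\noindent
\emph{Rounds of the first kind.} If $I\ge1/200$, Alice conveys an index $a$ with conditional probability $\alpha_a\mu_a(x)/\mu(x)$, and the players record it. The mutual information of $x$ and $a$ is $I$, so the expected cost is $O(I)$. The new row marginal is $\mu_a$. By Lemma \ref{lem:decomp} and concavity, $\Phi(\mu)+\Phi(\nu)$ falls by at least $\eps I$ in expectation. If $I<1/200\le I'$, Bob acts in the same way.

\medskip\noindent
\emph{Rounds of the second kind.} Suppose that $I,I'<1/200$. By Pinsker's inequality, there are $\mu_a$ and $\nu_b$ within total variation distance $1/20$ of $\mu$ and $\nu$. The sets
\[X'=\{x:\mu(x)\le2\mu_a(x)\},\qquad Y'=\{y:\nu(y)\le2\nu_b(y)\}\]
have measure at least $9/10$, so $\zeta(X'\times Y')\ge4/5$. The players announce and record whether $x\in X'$ and whether $y\in Y'$. Unless both hold, the round ends. If both hold, the marginals of the new state are at most $\frac52\mu_a$ and $\frac52\nu_b$. By Lemma \ref{lem:regular}, their value of $V$ is at most
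\[\tfrac{25}4V(\mu_a,\nu_b)=O(\tau^3)\le\tau^2/4.\]
The players then run the protocol of Lemma \ref{lem:deletion}, and halt if it answers or gives up.

\medskip
The quantity $\Phi(\mu)+\Phi(\nu)$ is nonnegative, starts at $O(\gamma\ell)$, and never increases in expectation. Hence the rounds of the first kind have total expected cost $O(\gamma\ell/\eps)=O(\gamma\ell^9)$.

Now consider the quantity that equals $\En^*(\zeta)+1/10$ while the protocol runs, and $0$ after it halts. It starts below $\gamma+1$ and never increases in expectation. By \eqref{eq:deletion}, a round of the second kind lowers its expectation by at least
\[\frac45\Big(\frac1{10}-2\tau\Big)+\frac D2\Pr[\text{give up}]\ge\frac1{20}+\frac D2\Pr[\text{give up}].\]
So the expected number of these rounds is $O(\gamma)$, and their total expected cost is $O(\gamma\ell)$. The probability of ever giving up or answering wrongly is $O(\gamma/D)$.

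It remains to simulate the list queries. The holder of the list $L$ sends $k=\lceil\log_2((|L|+1)D)\rceil$ in unary. The other player sends the value of a fresh public random $k$-bit function at the label $c$. The holder of $L$ reports whether some member of $L$ has this value, and if so takes that member to be $c$. The cost is $O(k)$, and the simulation fails with probability at most $|L|2^{-k}\le1/D$. Over the whole protocol, some simulation fails with probability $O(\gamma/D)$.

Finally, stop the protocol after $C\gamma\ell^9$ bits, where $C$ is a large absolute constant. By Markov's inequality, the error probability is at most $1/10+O(1/\gamma)\le1/3$. Therefore
\[\R(F)=O(\gamma\log^9\gamma).\qedhere\]
\end{proof}

\section*{AI statement}
The proofs and the text of this paper were produced by an AI model.

\begin{thebibliography}{99}

\bibitem{ACJR} A. Abiad, G. Coutinho, E. Juliano and L. Reijnders. A graph energy conjecture through the lenses of semidefinite programming. Preprint, 2025.

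\bibitem{BHT} I. Balla, L. Hambardzumyan and I. Tomon. Factorization norms and an inverse theorem for MaxCut. arXiv:2506.23989, 2025.

\bibitem{Bha} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem{CR} A. Chakrabarti and O. Regev. An optimal lower bound on the communication complexity of Gap-Hamming-Distance. \emph{SIAM J. Comput.} 41, 2012.

\bibitem{CMS} A. Chattopadhyay, N. S. Mande and S. Sherif. The log-approximate-rank conjecture is false. \emph{J. ACM} 67, 2020.

\bibitem{Eld} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.

\bibitem{GH} M. K. Goh and H. Hatami. Communication complexity of point-line incidences over the reals. arXiv:2606.25192, 2026.

\bibitem{Gro} V. Grolmusz. On the power of circuits with gates of low $L_1$ norms. \emph{Theoret. Comput. Sci.} 188, 1997.

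\bibitem{HJMR} P. Harsha, R. Jain, D. McAllester and J. Radhakrishnan. The communication complexity of correlation. \emph{IEEE Trans. Inform. Theory} 56, 2010.

\bibitem{HW} J. H\aa stad and A. Wigderson. The randomized communication complexity of set disjointness. \emph{Theory Comput.} 3, 2007.

\bibitem{KP} H. Kumar and S. Pragada. Energy and independence number. arXiv:2607.19817, 2026.

\bibitem{LS} N. Linial and A. Shraibman. Lower bounds in communication complexity based on factorization norms. \emph{Random Structures Algorithms} 34, 2009.

\bibitem{Mel} J.-F. M\'ela. Mesures $\eps$-idempotentes de norme born\'ee. \emph{Studia Math.} 72, 1982.

\bibitem{Pis} G. Pisier. Sur les espaces de Banach $K$-convexes. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1979--1980.

\bibitem{RST} E. R\"aty, B. Sudakov and I. Tomon. Positive discrepancy, MaxCut, and eigenvalues of graphs. Preprint, 2023.

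\bibitem{ST} B. Sudakov and I. Tomon. Matrix discrepancy and the log-rank conjecture. Preprint, 2023.

\end{thebibliography}

\end{document}
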